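\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{te}{Theorem}[section]
\newtheorem{coro}[te]{Corollary}
\newtheorem{defn}[te]{Definition}
\newtheorem{lem}[te]{Lemma}
\numberwithin{equation}{section}

\def\a{{\boldsymbol a}} \def\b{{\boldsymbol b}} \def\e{{\boldsymbol e}}
\def\bv{{\boldsymbol v}} \def\x{{\boldsymbol x}} \def\y{{\boldsymbol y}}
\def\z{{\boldsymbol z}} \def\bxi{{\boldsymbol\xi}} \def\bal{{\boldsymbol\alpha}}
\def\R{{\mathbb R}} \def\Q{{\mathbb Q}} \def\Z{{\mathbb Z}} \def\C{{\mathbb C}}
\def\P{{\mathbb P}} \def\E{{\mathbb E}} \def\G{{\mathcal G}}
\def\eps{\varepsilon}

\begin{document}

\title[Random complete intersections in homogeneous spaces]{The Hasse principle for random complete intersections in homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G12, 14M17, 11H06, 37A17}
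\keywords{Hasse principle, homogeneous spaces, Gushel--Mukai threefolds}

\begin{abstract}
Let $Y\subset\P^{N-1}$ be a rational homogeneous space over $\Q$ of Picard rank one, other than a projective space. Examples are Grassmannians and smooth isotropic quadrics of dimension at least three. We intersect $Y$ with random hypersurfaces of degrees $d_1,\ldots,d_r\geq 2$. Whenever these degrees lie in the Fano range, we prove that the proportion of intersections satisfying the Hasse principle converges to $1$, and that a positive proportion have a rational point. We obtain the same conclusion for Gushel--Mukai threefolds.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

This paper concerns random Diophantine equations whose variables are confined to a fixed projective variety. We first set up the notation. Let $Y\subset\P^{N-1}$ be a smooth, geometrically integral projective variety over $\Q$, and fix natural numbers $d_1,\ldots,d_r$. Write $\nu_d(\x)$ for the vector of all monomials of degree $d$ in $\x=(x_1,\ldots,x_N)$, and put
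\[
N_i=\binom{N+d_i-1}{d_i},\qquad M=N_1+\cdots+N_r,\qquad D=d_1+\cdots+d_r.
\]
A vector $\a=(\a_1,\ldots,\a_r)\in\Z^M$, with $\a_i\in\Z^{N_i}$, determines the variety
\[
X_{\a}=\{\x\in Y:\ \langle\a_i,\nu_{d_i}(\x)\rangle=0\ (1\leq i\leq r)\}.
\]
For $A,H\geq1$, let $\mathcal E(A,H)$ be the set of $\a\in\Z^M$ with $\|\a\|_\infty\leq A$ such that $X_\a$ is everywhere locally soluble but has no rational point of height at most $H$. If $\#\mathcal E(A,H)=o(A^M)$ for some $H=H(A)$, then almost all $X_\a$ satisfy the Hasse principle.

A conjecture of Colliot-Th\'el\`ene predicts that the Brauer--Manin obstruction accounts for every failure of the Hasse principle on a smooth Fano variety. For Fano hypersurfaces in projective space, Poonen and Voloch \cite{PV} conjectured that almost all satisfy the Hasse principle. Browning, Le Boudec and Sawin \cite{BLS} proved this in every case other than cubic surfaces. Earlier, Br\"udern and Dietmann \cite{BD} had treated diagonal forms in sufficiently many variables. Local solubility in products of projective spaces was studied by Fisher, Ho and Park \cite{FHP}.

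Many Fano varieties are cut out instead inside Grassmannians and other homogeneous spaces. Here the analogue of the conjecture of Poonen and Voloch appears to have remained open. The new difficulty is that the integer vectors lying over $Y$ form a sparse subset of $\Z^N$, so that an estimate valid for most of $\Z^N$ may fail for all of them. Our purpose is to prove this analogue throughout the Fano range, for equations of degree at least two.

Let $G$ be a simply connected, $\Q$-almost simple algebraic group, not necessarily split. Let $P$ be a maximal proper parabolic $\Q$-subgroup, and put $Y=G/P$. The Picard group of $Y$ is generated by a very ample line bundle $L$. We embed $Y$ in $\P^{N-1}$ by any basis of $H^0(Y,L)$, and we define $\kappa$ by $-K_Y=\kappa L$. The Fano range for $X_\a$ is then $D<\kappa$.

\begin{te}\label{main}
Let $Y=G/P$ be as above, and suppose that $Y$ is not a projective space. Suppose that $D<\kappa$, and that either $d_i\geq2$ for all $i$, or $\kappa-D\geq 2r$. Then, for every function $\psi(A)$ tending to infinity, one has
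\[
\#\mathcal E\bigl(A,A^{r/(\kappa-D)}\psi(A)\bigr)=o(A^M).
\]
Moreover, $X_\a(\Q)\neq\emptyset$ for $\gg A^M$ vectors $\a$ with $\|\a\|_\infty\leq A$.
\end{te}

\begin{coro}\label{cor}
Suppose that $r=1$, or that $d_i\geq 2$ for all $i$. Then almost all $X_\a$ satisfy the Hasse principle in each of the following cases.
\begin{enumerate}
\item[(i)] $Y$ is the Grassmannian $\mathrm{Gr}(k,n)$ in its Pl\"ucker embedding, with $2\leq k\leq n-2$ and $D<n$.
\item[(ii)] $Y$ is any fixed smooth quadric in $\P^{N-1}$, with $N\geq5$ and $D<N-2$.
\end{enumerate}
\end{coro}

\begin{proof}
One has $\kappa=n$ in (i), and $\kappa=N-2$ in (ii). Thus $\kappa\geq3$, and Theorem \ref{main} applies also when $r=d_1=1$. If the quadric has no rational point, then no $X_\a$ is everywhere locally soluble, by the Hasse--Minkowski theorem.
\end{proof}

The method is not confined to homogeneous spaces. Let $Z\subset\P^9$ be the smooth quintic del Pezzo fourfold given in Pl\"ucker coordinates by
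\begin{equation}\label{Zdef}
Z=\mathrm{Gr}(2,5)\cap\{p_{14}+p_{25}=p_{24}+p_{35}=0\}.
\end{equation}
Its smooth quadric sections are Gushel--Mukai threefolds, that is, prime Fano threefolds of genus $6$. Over $\C$, the general such threefold arises in this way (see \cite{DK}).

\begin{te}\label{GM}
Let $Y=Z$, $r=1$ and $d_1=2$. Then, for every function $\psi(A)$ tending to infinity, one has $\#\mathcal E(A,A^{4/3}\psi(A))=o(A^M)$. Moreover, $X_\a(\Q)\neq\emptyset$ for $\gg A^M$ vectors $\a$ with $\|\a\|_\infty\leq A$.
\end{te}

Our results do not cover random linear sections of small index, such as the prime Fano threefolds of genus $7$ to $10$.

Both theorems come from one criterion, and we need some definitions to state it. For primitive vectors $\x,\y$, let $\G(\x,\y)$ be the greatest common divisor of the minors $x_iy_j-x_jy_i$, and let $\theta(\x,\y)$ be the sine of the angle between $\x$ and $\y$. Write $\widehat Y$ for the affine cone over $Y$ with its vertex removed.

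\begin{defn}\label{family}
A sampling family of type $(\sigma,\eta,s)$ on $Y$ consists of functions $w_H\geq0$, one for each large $H$, supported on primitive vectors $\x\in\Z^N\cap\widehat Y$ with $|\x|\asymp H$, and having the following properties.
\begin{enumerate}
\item[(S1)] The measures $\sum_\x w_H(\x)\delta_{(\x/H,\x)}$ on $\R^N\times\widehat\Z^N$ converge weakly to a product $\mu=\prod_{p\leq\infty}\mu_p$ of probability measures.
\item[(S2)] One has $w_H(\x)\ll H^{-\sigma}$.
\item[(S3)] If $w_H(\x)>0$, then there are $N-1$ linearly independent integer vectors of length $O(H^\eta)$ orthogonal to $\x$.
\item[(S4)] Suppose that $w_H(\x)>0$, $q\in\mathbb N$ and $0<\theta\leq1$. Then the sum of $w_H(\y)$ over all $\y\neq\pm\x$ with $q\mid\G(\x,\y)$ and $\theta(\x,\y)\leq\theta$ is $O((\theta/q)^s)$.
\end{enumerate}
Let $\mathcal C_p\subset Y(\Q_p)$ be compact sets. The family covers $\prod_{p\leq\infty}\mathcal C_p$ if each point of each $\mathcal C_p$ has a representative in $\widehat Y(\Q_p)$ near which $\mu_p$ is bounded below by a positive multiple of Haar measure in local analytic coordinates.
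\end{defn}

\begin{te}\label{criterion}
Put $\tau=2\eta$ if $d_i\geq2$ for all $i$, and $\tau=1+2\eta$ otherwise. Suppose that $\eta>0$ and
\begin{equation}\label{conditions}
r\tau<\sigma-D,\qquad s>r+1.
\end{equation}
Suppose that $\prod_{p\leq\infty}Y(\Q_p)$ is a non-empty finite union of sets, each covered by a sampling family of type $(\sigma,\eta,s)$. Then the conclusions of Theorem $\ref{main}$ hold for $Y$, with $\sigma$ in place of $\kappa$.
\end{te}

The proof of Theorem \ref{criterion} follows the variance strategy of \cite{BD} and \cite{BLS}, in which one counts the equations vanishing at two given points. We use only points satisfying (S3). This lets us count asymptotically for every pair of points, so that no exceptional pairs need to be estimated. Discarding points with a skew lattice is in the spirit of Peyre's notion of freeness \cite{Pe17}.

The remaining work is to construct sampling families. Rational points on $G/P$ were counted in \cite{FMT} and shown to equidistribute in \cite{Pe95}. We parametrize them by expanding horospheres, as in \cite{MSG}. Property (S3) then follows from the non-divergence estimate of Kleinbock and Margulis \cite{KM98} and a Harder--Narasimhan argument, similar to the use of submodularity in \cite{ABRS}. For (S4), we show that congruent points repel each other in a Carnot quasi-metric, of the kind used in de Saxc\'e's work \cite{dS} on flag varieties.

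\subsection{Notation}
We write $|\cdot|$ for Euclidean norms. The height of a rational point is the norm of a primitive integer representative. We put $\Q_\infty=\R$. A lattice $\Lambda\subset\Z^n$ is primitive if $\Z^n/\Lambda$ is torsion-free. For $S\subset\Z^n$, we write $S^\perp$ for the lattice of integer vectors orthogonal to $S$. We say that a lattice is \emph{$T$-spanned} if its vectors of length at most $T$ generate its real span. Implicit constants may depend on $Y$, on the degrees and on the sampling family.

\section{Auxiliary lemmas}

We collect here the facts that we need from the geometry of numbers and from homogeneous dynamics.

\begin{lem}\label{det}
Let $\x,\y\in\Z^N$ be primitive with $\y\neq\pm\x$, and put $\nu=\nu_d(\x)$ and $\nu'=\nu_d(\y)$. Then $\G(\nu,\nu')=\G(\x,\y)$, and the same identity of ideals holds for primitive vectors over $\Z_p$. Furthermore,
\[
\det\nu^\perp=|\nu|,\qquad \det\{\nu,\nu'\}^\perp=\frac{|\nu\wedge\nu'|}{\G(\x,\y)},\qquad |\nu\wedge\nu'|\gg\theta(\x,\y)|\x|^d|\y|^d.
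\]
\end{lem}

\begin{proof}
These facts are standard (compare \cite{BLS}). Work over $\Z_p$, and suppose that $x_1$ is a unit. If $y_1$ is not a unit, then both ideals of minors are trivial. Otherwise we may rescale so that $x_1=y_1=1$, and both ideals are generated by the differences $x_j-y_j$. The determinants follow from \cite[Lemma 2.1]{BD}. The last bound holds because the Veronese map embeds real projective space.
\end{proof}

\begin{lem}\label{gauss}
Let $\Lambda$ be a $\delta A$-spanned lattice of rank $n$. Let $Q$ be a quadratic form on its real span, with $|\b|^2\leq Q(\b)\leq C|\b|^2$. Then, as $\delta\to0$ with $n$ and $C$ fixed,
\[
\sum_{\b\in\Lambda}e^{-\pi Q(\b/A)}=(1+o(1))\frac{A^n}{\det\Lambda}\int_{\Lambda\otimes\R}e^{-\pi Q(\b)}\,d\b.
\]
\end{lem}

\begin{proof}
Every non-zero vector of the dual lattice has length at least $1/(\delta A)$. The claim therefore follows from Poisson summation.
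\end{proof}

\begin{lem}\label{classical}
The following hold, with constants depending only on the dimensions.
\begin{enumerate}
\item[(i)] If the non-zero vectors of a lattice have length at least $\delta$, then its dual is $O(1/\delta)$-spanned.
\item[(ii)] If a symmetric convex body $\mathcal B\subset\R^j$ contains $j$ independent vectors of a lattice $\Lambda$, then it contains $O(\mathrm{vol}\,\mathcal B/\det\Lambda)$ points of $\Lambda$.
\item[(iii)] There are $O(T^n)$ primitive sublattices of $\Z^n$ of determinant at most $T$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is Mahler's transference theorem, and (ii) follows from Minkowski's second theorem; see \cite[Chapter VIII]{Ca}. For (iii), see \cite{Sch}.
\end{proof}

\begin{lem}\label{horo}
Let $\Gamma$ be an irreducible lattice in a connected semisimple Lie group $\mathsf G$ with finite centre and no compact factors. Let $(t_H)_{H>0}$ be a non-trivial one-parameter subgroup whose adjoint action is diagonalizable over $\R$. Let $\mathcal B$ be a bounded open subset of its expanding horospherical subgroup. Then, for $\Phi\in C_c(\mathsf G/\Gamma)$, the mean of $\Phi(t_Hu\Gamma)$ over $u\in\mathcal B$ tends to the mean of $\Phi$ over $\mathsf G/\Gamma$ as $H\to\infty$.
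\end{lem}

\begin{proof}
See \cite[Proposition 2.2.1]{KM96}.
\end{proof}

\begin{lem}\label{KM}
Let $\mathcal B\subset\R^m$ be a ball, let $h:\R^m\to\mathrm{GL}_n(\R)$ be a polynomial map of degree at most $l$, and let $0<\delta\leq\delta_0\leq1/n$. Suppose that $\sup_{u\in\mathcal B}\det(h(u)\Lambda)\geq\delta_0$ for every non-zero primitive lattice $\Lambda\subset\Z^n$. Then the proportion of $u\in\mathcal B$ for which $h(u)\Z^n$ has a non-zero vector of length less than $\delta$ is $O((\delta/\delta_0)^c)$. Here $c>0$ and the implicit constant depend only on $l,m,n$.
\end{lem}

\begin{proof}
See \cite[Theorem 5.2]{KM98}. Polynomials of bounded degree are good functions in the sense of that theorem.
\end{proof}

\section{A lattice counting problem}\label{sec3}

Throughout Sections \ref{sec3} to \ref{sec5}, we fix a sampling family satisfying \eqref{conditions}. We may suppose that $\psi(A)\leq\log A$, and we put
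\[
H=A^{r/(\sigma-D)}\psi(A)^{1/2}.
\]
Then, as $A\to\infty$, one has
\begin{equation}\label{sizes}
H^\tau=o(A)\qquad\text{and}\qquad A^rH^{D-\sigma}=o(1).
\end{equation}

\begin{lem}\label{spanned}
Let $\x,\y$ lie in the support of $w_H$, with $\y\neq\pm\x$, and let $d$ be one of $d_1,\ldots,d_r$. Then $\nu_d(\x)^\perp$ and $\{\nu_d(\x),\nu_d(\y)\}^\perp$ are $O(H^\tau)$-spanned.
\end{lem}

\begin{proof}
By (S3), the linear forms vanishing at $\x$ have a basis $\ell_1,\ldots,\ell_{N-1}$ with integer coefficients of size $O(H^\eta)$. Let $\ell'_1,\ldots,\ell'_{N-1}$ be such a basis for $\y$. The products of the $\ell_j$ with monomials of degree $d-1$ span the forms of degree $d$ vanishing at $\x$. This proves the first claim.

Suppose that $d\geq2$. Choose rational coordinates $z_1,\ldots,z_N$ in which $\x$ and $\y$ are the first two basis vectors. The forms vanishing at both points are spanned by the monomials other than $z_1^d$ and $z_2^d$. Each such monomial is divisible by some $z_jz_k$ with $j\neq1$ and $k\neq2$. Hence these forms are spanned by the products of the $\ell_j\ell'_k$ with monomials of degree $d-2$ in the original coordinates. These products have coefficients $O(H^{2\eta})$.

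If $d=1$, we may suppose that $\ell_1(\y)\neq0$. We then use the forms $\ell_1(\y)\ell_j-\ell_j(\y)\ell_1$ with $j\geq2$, whose coefficients are $O(H^{1+2\eta})$.
\end{proof}

We now count coefficient vectors with a Gaussian weight. Define
\[
\E_AF=A^{-M}\sum_{\a\in\Z^M}e^{-\pi|\a|^2/A^2}F(\a).
\]
Let $\mathbf P$ be the product of the measure $e^{-\pi|\bal|^2}d\bal$ on $\R^M$ and Haar probability measure on $\widehat\Z^M$. Under $\E_A$, the distribution of $(\a/A,\a)$ converges weakly to $\mathbf P$.

Let $I_\x(\a)$ equal $A^rH^D$ if $\x\in X_\a$, and $0$ otherwise. We shall compare this with a smoothed version. For $m\in\mathbb N$ and $\omega=(\bxi,\z)\in\R^N\times\widehat\Z^N$, with $|\bxi|\asymp1$ and $\z$ primitive, put
\[
J_{m,\omega}(\bal,\a)=\prod_{i=1}^r me^{-\pi m^2\langle\bal_i,\nu_{d_i}(\bxi)\rangle^2}\cdot m!\,\mathbf 1\bigl[\langle\a_i,\nu_{d_i}(\z)\rangle\equiv0\bmod m!\bigr].
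\]
Inside $\E_A$, we always take $\bal=\a/A$. For a second such point $\omega'=(\bxi',\z')$, write $\nu_i=\nu_{d_i}(\bxi)$ and $\nu_i'=\nu_{d_i}(\bxi')$, and put
\[
\Delta(\bxi,\bxi';\zeta,\zeta')=\prod_{i=1}^r\bigl((|\nu_i|^2+\zeta^2)(|\nu_i'|^2+\zeta'^2)-\langle\nu_i,\nu_i'\rangle^2\bigr)^{1/2}.
\]
Evaluating a Gaussian integral and using Lemma \ref{det}, we find that
\begin{equation}\label{Kdef}
K_m(\omega,\omega'):=\int J_{m,\omega}J_{m,\omega'}\,d\mathbf P=\frac{\gcd(m!,\G(\z,\z'))^r}{\Delta(\bxi,\bxi';1/m,1/m)}.
\end{equation}
This kernel is continuous, and it increases with $m$.

\begin{lem}\label{count}
Let $m$ be fixed and let $A\to\infty$. Uniformly for $\x,\y$ in the support of $w_H$ with $\y\neq\pm\x$, and for $\omega'=(\bxi',\z')$ in the support of $\mu$, one has
\begin{align}
\E_AI_\x^2&\ll A^rH^D,\label{c1}\\
\E_AI_\x I_\y&=(1+o(1))\frac{\G(\x,\y)^r}{\Delta(\x/H,\y/H;0,0)},\label{c2}\\
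\E_AI_\x J_{m,\omega'}&=(1+o(1))\frac{\gcd(m!,\G(\x,\z'))^r}{\Delta(\x/H,\bxi';0,1/m)}.\label{c3}
\end{align}
\end{lem}

\begin{proof}
Each mean is a product over $i$ of Gaussian sums over lattices. By Lemma \ref{spanned} and \eqref{sizes}, the lattices occurring in \eqref{c1} and \eqref{c2} are $o(A)$-spanned. These two estimates thus follow from Lemmas \ref{det} and \ref{gauss}.

For \eqref{c3}, write $\nu=\nu_{d_i}(\x/H)$ and $\nu'=\nu_{d_i}(\bxi')$. The relevant lattice is the sublattice of $\nu_{d_i}(\x)^\perp$ on which $\langle\a_i,\nu_{d_i}(\z')\rangle\equiv0\bmod m!$. Its index is $m!/\gcd(m!,\G(\x,\z'))$, so it too is $o(A)$-spanned. We apply Lemma \ref{gauss}, and note that
\[
\frac1{|\nu|}\int_{\langle\b,\nu\rangle=0}me^{-\pi|\b|^2-\pi m^2\langle\b,\nu'\rangle^2}\,d\b=\bigl(|\nu|^2(|\nu'|^2+m^{-2})-\langle\nu,\nu'\rangle^2\bigr)^{-1/2}.\qedhere
\]
\end{proof}

\section{A mean value estimate}\label{sec4}

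Define a weighted count of rational points, and a truncated product of local densities, by
\[
\mathcal I(\a)=\sum_\x w_H(\x)I_\x(\a),\qquad \mathcal J_m(\bal,\a)=\int J_{m,\omega}(\bal,\a)\,d\mu(\omega).
\]
The function $\mathcal J_m$ is bounded and continuous. We put
\[
\mathfrak M_m=\int\mathcal J_m^2\,d\mathbf P=\iint K_m\,d\mu\,d\mu,\qquad \mathfrak M=\lim_{m\to\infty}\mathfrak M_m.
\]

\begin{lem}\label{variance}
One has $\mathfrak M<\infty$ and $\limsup_{A\to\infty}\E_A\mathcal I^2\leq\mathfrak M$. Moreover,
\[
\limsup_{A\to\infty}\E_A(\mathcal I-\mathcal J_m)^2\leq\mathfrak M-\mathfrak M_m.
\]
\end{lem}

\begin{proof}
Write $K(\x,\y)$ for the fraction in \eqref{c2}. By Lemma \ref{det}, one has $K(\x,\y)\ll(\G(\x,\y)/\theta(\x,\y))^r$. We sort the pairs according to $q=\G(\x,\y)$ and the dyadic range of $\theta(\x,\y)$. For $T\geq0$, property (S4) gives
\begin{equation}\label{tail}
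\sum_{\substack{\y\neq\pm\x\\ \G(\x,\y)/\theta(\x,\y)>T}}w_H(\x)w_H(\y)K(\x,\y)\ll\sum_{\substack{q\geq1,\ j\geq0\\ 2^{j+1}q>T}}(2^jq)^{r-s}.
\end{equation}
Since $s>r+1$, the right hand side is finite, and it tends to $0$ as $T\to\infty$.

Put $\omega_\x=(\x/H,\x)$. By (S1), we have
\[
\mathfrak M_m=\lim_{H\to\infty}\sum_{\x,\y}w_H(\x)w_H(\y)K_m(\omega_\x,\omega_\y).
\]
The terms with $\y=\pm\x$ contribute $o(1)$, by (S2). In the remaining terms $K_m\leq K$. Hence \eqref{tail} with $T=0$ shows that $\mathfrak M<\infty$.

Next we expand $\E_A\mathcal I^2$. By \eqref{c1}, (S2) and \eqref{sizes}, the terms with $\y=\pm\x$ contribute $O(A^rH^{D-\sigma})=o(1)$. Given $\eps>0$, choose $T$ so that the left hand side of \eqref{tail} is at most $\eps$. The pairs not counted there satisfy $\G(\x,\y)\leq T$ and $\theta(\x,\y)\geq1/T$. For these we have $K(\x,\y)\leq(1+\eps)K_n(\omega_\x,\omega_\y)$, provided that $n$ is large in terms of $T$ and $\eps$. Thus \eqref{c2} gives
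\[
\limsup_{A\to\infty}\E_A\mathcal I^2\leq(1+\eps)\mathfrak M+\eps,
\]
and the second claim follows.

Finally, the fraction in \eqref{c3} is at least $K_m(\omega_\x,\omega')$, so that $\liminf\E_A\mathcal I\mathcal J_m\geq\mathfrak M_m$. Since $\E_A\mathcal J_m^2\to\mathfrak M_m$, the last claim follows on expanding the square.
\end{proof}

\section{Proof of Theorem \ref{criterion}}\label{sec5}

Suppose that our sampling family covers $\mathcal C=\prod_{p\leq\infty}\mathcal C_p$. An element of $\R^M\times\widehat\Z^M$ defines a system of equations over each $\Q_p$. Let $\mathcal S$ be the set of elements for which this system has a solution in $\mathcal C_p$ for every $p\leq\infty$. Since the $\mathcal C_p$ are compact, the set $\mathcal S$ is closed.

\begin{lem}\label{local}
For every $\eps>0$, there exists $\delta>0$ such that $\mathbf P(\mathcal S\cap\{\mathcal J_m\leq\delta\})\leq\eps$ for all large $m$.
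\end{lem}

\begin{proof}
As $\mu$ is a product measure, we have $\mathcal J_m=\prod_{p\leq\infty}\sigma_{p,m}$, where $\sigma_{p,m}$ depends only on the coordinate at $p$. For finite $p$ with $p^k\,\|\,m!$, this factor is $p^{kr}$ times the $\mu_p$-measure of the solutions modulo $p^k$. It has mean $1$, and by \eqref{Kdef} its mean square increases with $m$ to a limit $c_p\geq1$. Since $\mathfrak M<\infty$, the product of the $c_p$ converges. By independence and Chebyshev's inequality, we may therefore choose $p_0$ so that, for every $m$,
\[
\mathbf P\Bigl(\prod_{p_0<p<\infty}\sigma_{p,m}\leq\tfrac12\Bigr)\leq\frac\eps2.
\]

Now let $p\leq p_0$ or $p=\infty$. By Bertini's theorem, for almost every system over $\Q_p$, the map $\widehat Y(\Q_p)\to\Q_p^r$ given by the equations is a submersion at each of its zeros. If there is a zero in $\mathcal C_p$, then the covering property and the implicit function theorem show that $\liminf_m\sigma_{p,m}>0$. Hence the product of these finitely many factors has a positive lower limit almost everywhere on $\mathcal S$. For small $\delta$ and large $m$, it thus exceeds $2\delta$ on $\mathcal S$, outside a set of measure at most $\eps/2$.
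\end{proof}

\begin{proof}[Proof of Theorem $\ref{criterion}$]
Let $A$ be large, and let $\mathcal E$ be the set of $\a\in\mathcal E(A,A^{r/(\sigma-D)}\psi(A))$ for which $X_\a$ has an adelic point in $\mathcal C$. For $\a\in\mathcal E$, one has $\mathcal I(\a)=0$ and $(\a/A,\a)\in\mathcal S$. Therefore either $(\a/A,\a)$ lies in the closed set $\mathcal S\cap\{\mathcal J_m\leq\delta\}$, or else $|\mathcal I-\mathcal J_m|>\delta$. By weak convergence and Lemmas \ref{variance} and \ref{local},
\[
\limsup_{A\to\infty}\E_A\mathbf 1_{\mathcal E}\leq\eps+\delta^{-2}(\mathfrak M-\mathfrak M_m).
\]
Let $m\to\infty$, and then $\eps\to0$. The Gaussian weight is bounded below when $\|\a\|_\infty\leq A$, so that $\#\mathcal E=o(A^M)$. Summing over the finitely many sets $\mathcal C$ proves the first assertion.

The integral of $\mathcal J_m$ over $[-1,1]^M\times\widehat\Z^M$ is bounded below uniformly in $m$, because this is true of each $J_{m,\omega}$. Taking $m$ large in Lemma \ref{variance}, we deduce that $\E_A(\mathcal I\cdot\mathbf 1_{\|\a\|_\infty\leq A})\gg1$. Since $\E_A\mathcal I^2\ll1$, the Cauchy--Schwarz inequality shows that $\mathcal I(\a)>0$ for $\gg A^M$ vectors $\a$ with $\|\a\|_\infty\leq A$.
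\end{proof}

\section{Proof of Theorem \ref{main}}

The group $G$ acts on $V=H^0(Y,L)^*=\Q^N$ by an absolutely irreducible representation with finite kernel. For finite $p$, let $K_p$ be the stabilizer of $\Z_p^N$ in $G(\Q_p)$, and let $\Gamma$ be the stabilizer of $\Z^N$ in $G(\Q)$. The group $G(\R)$ is connected and has no compact factors. The congruence subgroups of $\Gamma$ are irreducible lattices in it, and $\Gamma$ is dense in $\prod_pK_p$ by strong approximation. We refer to \cite{PR} for these facts.

Fix any rational point of $Y$, with primitive representative $\e$. We may take $P$ to be its stabilizer. Then $P$ acts on $\e$ by a character $\lambda$, which generates the group of $\Q$-characters of $P$. Let $U$ be the unipotent radical of $P$. Choose a Levi subgroup over $\Q$, and let $U^-$ be the opposite unipotent group. The split part of the centre of the Levi subgroup has dimension one. Let $t_H$ be the element of its real identity component with $\lambda(t_H)=H$.

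We have decompositions over $\Q$,
\[
\mathrm{Lie}(U^-)=\bigoplus_{\alpha>0}\mathfrak n_\alpha,\qquad V=\bigoplus_{k\geq0}V_k,
\]
where $t_H$ acts by $H^{-\alpha}$ on $\mathfrak n_\alpha$, and by $H^{1-k}$ on $V_k$. The indices run over finite sets of rational numbers. One has $V_0=\Q\e$ and $\mathfrak n_\alpha V_k\subset V_{k+\alpha}$, and $P$ preserves each space $\bigoplus_{j\leq k}V_j$. The relation $-K_Y=\kappa L$ says that $\sum_\alpha\alpha\dim\mathfrak n_\alpha=\kappa$. Let $\beta$ be the largest $\alpha$ that occurs.

Note that either hypothesis of Theorem \ref{main} gives $\kappa\geq2r+1$.

\begin{lem}\label{beta}
One has $\kappa/\beta>r+1$.
\end{lem}

\begin{proof}
This is clear if $\beta\leq1$. Over $\C$, the group $G$ is a product of $n$ copies of an almost simple group, and $\lambda$ restricts to the same non-zero dominant weight $\lambda_0$ on each. Normalize the invariant inner product so that the highest root $\alpha_0$ satisfies $|\alpha_0|^2=2$. The cocharacter $t_H$ is proportional to the dual of $\lambda$, whence
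\[
\beta=\frac{l}{n|\lambda_0|^2},\qquad\text{where } l=(\alpha_0,\lambda_0)\in\mathbb N.
\]
Since $|\lambda_0|^2\geq l^2/2$, we have $\beta\leq1$ unless $n=l=1$. In that case $\lambda_0$ is a fundamental weight, and the possible values of $|\lambda_0|^2$ are as follows:
\[
\begin{array}{c|c|c|c|c|c|c}
A_j & B_j\ (j\geq3),\ D_j\ (j\geq4) & C_j & E_6 & E_7 & F_4 & G_2\\ \hline
i(j+1-i)/(j+1) & 1,\ j/4 & i/2 & 4/3 & 3/2 & 1 & 2/3
\end{array}
\]
Here $1\leq i\leq j$. Apart from projective spaces, the only values below $1$ come from $B_3$, with $(\kappa,\beta)=(6,4/3)$, and from $G_2$, with $(\kappa,\beta)=(5,3/2)$. In both cases $r\leq2$ and $\kappa/\beta>3$.
\end{proof}

The group $P$ acts on $\overline V=V/\Q\e$, which contains the lattice $\Lambda_0=\Z^N/\Z\e$. Let $\mathcal B\subset U(\R)$ be a ball in exponential coordinates.

\begin{lem}\label{round}
Let $\eta>1/(N-1)$. Let $\mathcal B_H$ be the set of $u\in\mathcal B$ such that every non-zero vector of $t_Hu\Lambda_0$ has length at least $H^{-\eta}$. Then the measure of $\mathcal B\setminus\mathcal B_H$ tends to $0$ as $H\to\infty$.
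\end{lem}

\begin{proof}
For a subspace $E\subset\overline V\otimes\C$ with Pl\"ucker vector $w_E$, let $\deg E$ be the largest exponent of $H$ occurring in $t_Hw_E$. Let $F_c$ be the sum of the eigenspaces of $t_H$ with exponent at most $c$. Then
\[
\deg E=\dim E-\int_{-\infty}^1\dim(E\cap F_c)\,dc,
\]
and consequently
\[
\deg(E+E')+\deg(E\cap E')\leq\deg E+\deg E'.
\]
Put $\deg^*E=\max_{g\in P(\C)}\deg(gE)$. The maximum is attained on a dense Zariski open set, so $\deg^*$ satisfies the same inequality.

Let $c_0$ be the least value of $\deg^*E/\dim E$ for $E\neq0$. The subspaces attaining $c_0$ are closed under sums. The largest of them, say $E_0$, is therefore stable under $P(\C)$ and under $\mathrm{Aut}(\C)$. Its preimage in $V\otimes\C$ is a $P$-stable subspace defined over $\Q$, and so $P$ acts on its determinant by $\lambda^l$ for some $l\in\Z$. Thus $\deg^*E_0=l-1$.

Suppose that $E_0$ is a proper subspace. Since $V$ is irreducible, its preimage defines a non-constant map from $Y$ to a Grassmannian. This map pulls $\mathcal O(1)$ back to $L^l$, so $l\geq1$ and $c_0\geq0$. But $\deg^*\overline V=-1$, which is a contradiction. We conclude that $c_0=-1/(N-1)$.

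The Levi subgroup commutes with $t_H$, so the maximum defining $\deg^*$ is attained on $U$. Let $w\in\bigwedge^j(\overline V\otimes\R)$ be a decomposable unit vector. It follows that the projection of $uw$ to the eigenspaces with exponent at least $-j/(N-1)$ is a non-zero polynomial in $u$. By compactness of the Grassmannian,
\[
\sup_{u\in\mathcal B}|t_Huw|\gg H^{-j/(N-1)}
\]
uniformly in $w$ and $H\geq1$. We may now apply Lemma \ref{KM} to $h(u)=H^{1/(N-1)}t_Hu$, in a basis of $\Lambda_0$, with $\delta\asymp H^{1/(N-1)-\eta}$.
\end{proof}

Fix $g_0\in G(\R)$. Let $\phi\geq0$ be a continuous function with $\phi(g_0)>0$, compactly supported in the open set $g_0U^-(\R)P(\R)$. Define
\[
w_H(\x)=\int_{\mathcal B_H}\ \sum_{\substack{\gamma\in\Gamma\\ \gamma^{-1}\e=\x}}\phi\bigl((t_Hu\gamma)^{-1}\bigr)\,du.
\]
If $w_H(\x)>0$, then there are $u\in\mathcal B_H$ and $\gamma\in\Gamma$ such that
\begin{equation}\label{param}
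g=(t_Hu\gamma)^{-1}\in\mathrm{supp}\,\phi\qquad\text{and}\qquad\x=\gamma^{-1}\e=Hg\e.
\end{equation}
In particular, $\x$ is primitive and $|\x|\asymp H$.

\begin{lem}\label{S123}
After multiplication of $\phi$ by a constant, the functions $w_H$ satisfy {\rm(S1)}, {\rm(S2)} and {\rm(S3)}, with $\sigma=\kappa$. The measure $\mu_\infty$ is proportional to the image of $\phi(g)\,dg$ under $g\mapsto g\e$, and $\mu_p$ is the image of Haar probability measure on $K_p$.
\end{lem}

\begin{proof}
The sum $\sum_{\gamma\in\Gamma}\phi((g\gamma)^{-1})$ is a bounded function of $g$. By Lemma \ref{round}, we may therefore replace $\mathcal B_H$ by $\mathcal B$ when proving (S1). Let $F$ be continuous on $\R^N$, and let $\Gamma(q)$ be the kernel of the action of $\Gamma$ modulo $q$. We apply Lemma \ref{horo} to the function
\[
g\Gamma(q)\mapsto\sum_{\gamma\in\Gamma(q)\gamma_0}\phi((g\gamma)^{-1})F((g\gamma)^{-1}\e).
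\]
Its mean is proportional to $\int\phi(g)F(g\e)\,dg$, and it does not depend on $\gamma_0\in\Gamma$. Together with strong approximation, this proves (S1).

Conjugation by $t_H^{-1}$ keeps bounded subsets of $P(\R)$ bounded, uniformly for $H\geq1$. Suppose that $(u,\gamma)$ and $(u',\gamma')$ both satisfy \eqref{param} with the same $\x$. Then $t_Hu\gamma\gamma'^{-1}u'^{-1}t_H^{-1}$ is a bounded element of $P(\R)$. Hence $\gamma\gamma'^{-1}$ is bounded, and only $O(1)$ elements $\gamma$ occur. If $\gamma=\gamma'$, then $t_Huu'^{-1}t_H^{-1}$ is bounded, which confines $u$ to a set of measure $O(H^{-\kappa})$. This proves (S2).

By \eqref{param}, the bounded element $g^{-1}$ maps $\Z^N/\Z\x$ onto $t_Hu\Lambda_0$. The non-zero vectors of $\Z^N/\Z\x$ thus have length $\gg H^{-\eta}$. The dual of this lattice is $\x^\perp$, so (S3) follows from Lemma \ref{classical}(i).
\end{proof}

\begin{lem}\label{S4}
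The functions $w_H$ satisfy {\rm(S4)} with $s=\kappa/\beta$.
\end{lem}

\begin{proof}
For $n=\exp(\sum_\alpha X_\alpha)\in U^-(\R)$, with $X_\alpha\in\mathfrak n_\alpha\otimes\R$, put $\|n\|=\max_\alpha|X_\alpha|^{1/\alpha}$. Then
\[
\|t_H^{-1}nt_H\|=H\|n\|\qquad\text{and}\qquad\|nn'\|\ll\|n\|+\|n'\|.
\]
The ball $\|n\|\leq R$ has Haar measure proportional to $R^\kappa$.

For each $\x$ in the support of $w_H$, choose $u,\gamma,g$ as in \eqref{param}. Write $g=g_0n_\x b_\x$, where $n_\x\in U^-(\R)$ and $b_\x\in P(\R)$ are bounded. We claim that if $\y\neq\pm\x$ also lies in the support, and $q\mid\G(\x,\y)$, then
\begin{equation}\label{repel}
\|n_\x^{-1}n_\y\|\gg q^{1/\beta}H^{-1}.
\end{equation}

Put $\z=\gamma\y$, where $\gamma$ is the element chosen for $\x$. Then $\z$ is a primitive vector on $\widehat Y$, with $\z\neq\pm\e$ and $q\mid\G(\e,\z)$. By \eqref{param},
\[
\z=\lambda(b_\y)\,b\,n\e,\qquad\text{where}\quad b=u^{-1}t_H^{-1}b_\x^{-1}t_H\quad\text{and}\quad n=t_H^{-1}n_\x^{-1}n_\y t_H.
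\]
The element $b\in P(\R)$ is bounded. Let $k>0$ be the largest index for which the component $\z_k$ of $\z$ in $V_k$ is non-zero. Since $b$ preserves the filtration of $V$, the norm $|\z_k|$ is comparable to that of the $V_k$-component of $n\e$. The latter is a polynomial in the coordinates $X_\alpha$ of $n$, homogeneous of degree $k$ when $X_\alpha$ is given degree $\alpha$. Hence
\begin{equation}\label{upper}
|\z_k|\ll\|n\|^k=\bigl(H\|n_\x^{-1}n_\y\|\bigr)^k.
\end{equation}

Every monomial of this polynomial has ordinary degree at least $j=\lceil k/\beta\rceil$. Let $\ell$ be a coordinate of the projection $V\to V_k$, in a fixed rational basis. Then the restriction of $\ell$ to $Y$ vanishes to order at least $j$ at the point $\e$. Let $I$ be the ideal generated by the linear forms vanishing at $\e$, and let $I_Y$ be the ideal of $Y$. For some $m$, it follows that $x_i^m\ell\in I^j+I_Y$ for all $i$. The integral linear forms in $I$ take values divisible by $q$ at $\z$. On clearing denominators, and using that $\z$ is primitive, we obtain $C\ell(\z)\in q^j\Z$ for a fixed natural number $C$. Therefore $|\z_k|\gg q^{k/\beta}$. With \eqref{upper}, this proves \eqref{repel}.

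Now consider the vectors $\y$ counted in (S4), and suppose that there is at least one. Since $\theta(\x,\y)\leq\theta$, the coordinates of $n_\x^{-1}n_\y$ are $O(\theta)$, so that $\|n_\x^{-1}n_\y\|\ll\theta^{1/\beta}$. In particular, \eqref{repel} gives $q^{1/\beta}H^{-1}\ll\theta^{1/\beta}$. Any two of these vectors $\y$ are proportional modulo $q$, so \eqref{repel} applies to them unless they agree up to sign. Comparing volumes of balls, we find that their number is $O(H^\kappa(\theta/q)^{\kappa/\beta})$. The lemma now follows from (S2).
\end{proof}

\begin{proof}[Proof of Theorem $\ref{main}$]
We have constructed sampling families of type $(\kappa,\eta,\kappa/\beta)$ for every $\eta>1/(N-1)$. The map $g\mapsto g\e$ from $G$ to $\widehat Y$ is a submersion. Hence the family attached to $\e$ and $g_0$ covers the product of a compact neighbourhood of $g_0\e$ in $Y(\R)$ with the orbits of $\e$ in $Y(\Q_p)$ under the groups $K_p$.

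All $K_p$-orbits on $Y(\Q_p)$ are open, and $K_p$ is transitive for all but finitely many $p$. The variety $Y$ is smooth and rational, so it satisfies weak approximation. Each orbit of $\prod_pK_p$ thus contains a rational point. Moreover, $G(\R)$ is transitive on $Y(\R)$. By compactness, finitely many of our families cover $\prod_{p\leq\infty}Y(\Q_p)$.

It remains to verify \eqref{conditions}. The second inequality is Lemma \ref{beta}. By \cite{KO} we have $\kappa\leq\dim Y+1$, and $\dim Y\leq N-2$ because $Y$ is not a projective space. Hence $2r\leq\kappa-1<N-1$, and we may choose $\eta$ so that $2r\eta<1$. If all $d_i\geq2$, then $r\tau<1\leq\kappa-D$. Otherwise $r\tau<r+1\leq\kappa-D$. Theorem \ref{criterion} now completes the proof.
\end{proof}

\section{Proof of Theorem \ref{GM}}

We shall construct one sampling family of type $(11/4,1/3,35/16)$ which covers all adelic points of $Z$. For $r=1$ and $D=2$, the conditions \eqref{conditions} then read $2/3<3/4$ and $35/16>2$. Theorem \ref{GM} will therefore follow from Theorem \ref{criterion}.

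Identify $\Z^{10}$ with $\bigwedge^2\Z^5$, and regard the two linear forms in \eqref{Zdef} as alternating forms $\omega_1,\omega_2$ on $\Z^5$. Over every field, each non-zero combination $s\omega_1+t\omega_2$ has a one-dimensional kernel, spanned by $(t^2,-st,s^2,0,0)$. Thus the linear forms $\omega_1(\bv,\cdot)$ and $\omega_2(\bv,\cdot)$ are dependent precisely when $\bv$ lies on the cone $C$ over a smooth conic. This cone has codimension $3$.

Call $\bv\in\Z^5$ \emph{admissible} if its reduction modulo every prime lies off $C$. For such $\bv$, define
\[
M_\bv=\{\b\in\Z^5:\ \omega_1(\bv,\b)=\omega_2(\bv,\b)=0\},\qquad \Lambda_\bv=\bv\wedge M_\bv.
\]
These are primitive lattices, of ranks $3$ and $2$. For a primitive vector $\x\in\Z^{10}$ on $\widehat Z$, let $\Pi_\x\subset\Z^5$ be the corresponding primitive lattice of rank $2$, so that $\det\Pi_\x=|\x|$. Then $\x\in\Lambda_\bv$ if and only if $\bv\in\Pi_\x$.

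Let $\phi_1\geq0$ be continuous and compactly supported in $\R^5\setminus C(\R)$. By compactness, we may choose it to be positive somewhere on each plane parametrized by $Z(\R)$. Let $\phi_2\geq0$ be continuous, compactly supported in $\R^{10}\setminus\{0\}$, and positive on the unit sphere. Put $B=H^{3/8}$. For admissible $\bv$ with $\phi_1(\bv/B)>0$, one has
\begin{equation}\label{GMdet}
\det M_\bv=|\omega_1(\bv,\cdot)\wedge\omega_2(\bv,\cdot)|\asymp B^2,\qquad\det\Lambda_\bv=|\bv|\det M_\bv\asymp B^3.
\end{equation}

Call $(\bv,\x)$ a \emph{good pair} if $\bv$ is admissible, $\x$ is a primitive vector of $\Lambda_\bv$, and
\begin{enumerate}
\item[(a)] no lattice of rank $2$ in $\Z^5$ with determinant at most $B^{5/9}$ contains $\bv$;
\item[(b)] no lattice of rank $3$ in $\Z^5$ with determinant at most $B$ contains $\Pi_\x$.
\end{enumerate}
With a normalizing constant $c>0$, define
\[
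w_H(\x)=\frac{c\,\phi_2(\x/H)}{B^5H^2}\sum_{\bv:\ (\bv,\x)\text{ good}}\phi_1(\bv/B)\det\Lambda_\bv.
\]
Since $B^2=o(H)$, the lattice $\Pi_\x$ cannot contain two independent vectors of length $O(B)$. Hence $\x$ determines $\bv$ up to sign, and
\begin{equation}\label{GMweight}
w_H(\x)\ll B^{-2}H^{-2}=B^{-22/3}=H^{-11/4}.
\end{equation}
This is (S2).

\begin{lem}
For a suitable $c$, property {\rm(S1)} holds, and the limit measure has the covering property for $\prod_{p\leq\infty}Z(\Q_p)$.
\end{lem}

\begin{proof}
By Lemma \ref{classical}(iii), condition (a) fails for $O(B^{25/9}\cdot B^2)=o(B^5)$ vectors $\bv$ of length $O(B)$. Since $C$ has codimension at least two, Ekedahl's sieve \cite{Ek} applies. It shows that the remaining admissible vectors $(\bv/B,\bv)$ equidistribute with respect to the product of Lebesgue measure and the Haar measures on the sets of $\bv\in\Z_p^5$ whose reduction lies off $C$.

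If (a) holds, then the first minimum of $\Lambda_\bv$ exceeds $B^{5/9}$. Its second minimum is therefore $O(B^{22/9})=O(HB^{-2/9})$. By M\"obius inversion, the primitive vectors $(\x/H,\x)$ of $\Lambda_\bv$ equidistribute, uniformly in $\bv$, in the product of $\Lambda_\bv\otimes\R$ and the primitive part of $\Lambda_\bv\otimes\widehat\Z$. The reduction of $\Lambda_\bv$ modulo any integer depends only on that of $\bv$. This gives (S1) when condition (b) is ignored.

Suppose that (b) fails, with a primitive lattice $E$. Then $E\neq M_\bv$ by \eqref{GMdet}, so that $\Pi_\x=E\cap M_\bv$. Each such $E$ is $O(B)$-spanned, and so contains $O(B^3/\det E)$ vectors $\bv$ of length $O(B)$. By Lemma \ref{classical}(iii), there are $O(B^7)$ pairs $(\bv,\x)$ of this kind. In view of \eqref{GMweight}, their total weight is $o(1)$.

The measure $\mu_p$ is the image, under $(\bv,\x)\mapsto\x$, of a measure with a continuous density on the variety of pairs with $\x\in\widehat Z$, $\bv\notin C$ and $\bv\wedge\x=0$. This map is a submersion. A line over $\mathbb F_p$ has at least three points, and it meets a smooth conic in at most two. Hence every point of $Z(\Q_p)$ comes from a pair at which the density is positive. At the real place, the same holds by the choice of $\phi_1$ and $\phi_2$.
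\end{proof}

\begin{lem}
Property {\rm(S3)} holds with $\eta=1/3$.
\end{lem}

\begin{proof}
We must span the alternating forms vanishing on $\Pi_\x$ by integral forms of size $O(H^{1/3})$. These are the forms $\omega$ for which $\omega(\bv,\cdot)\in\Pi_\x^\perp\otimes\Q$.

The kernel of the map $\omega\mapsto\omega(\bv,\cdot)$ is spanned by $\bigwedge^2\bv^\perp$. By (a), the non-zero vectors of $\Z^5/\Z\bv$ have length $\gg B^{-4/9}$. Thus $\bv^\perp$ is $O(B^{4/9})$-spanned, and the kernel is spanned by integral forms of size $O(B^{8/9})=O(H^{1/3})$.

By Minkowski's theorem, $\Pi_\x^\perp$ contains a non-zero $\ell$ of size $O(H^{1/3})$. By admissibility and \eqref{GMdet}, the forms $\omega_i(\bv,\cdot)$ are a basis of a primitive lattice whose non-zero vectors have length $\gg B$. Hence $\omega_1(\bv,\cdot)$, $\omega_2(\bv,\cdot)$ and $\ell$ span $\Pi_\x^\perp\otimes\Q$. We complete the spanning set with $\omega_1$, $\omega_2$ and $e_j^*\wedge\ell$, where $e_j^*$ is a coordinate function not vanishing at $\bv$.
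\end{proof}

\begin{lem}
Property {\rm(S4)} holds with $s=35/16$.
\end{lem}

\begin{proof}
Put $\rho=\theta/q$. Let $\x$ come from the good pair $(\bv,\x)$, and let $(\bv',\y)$ be a good pair for which $\y$ is counted in (S4). We have $\bv'\wedge\y=0$ in $\bigwedge^3\Z^5$. It follows that $\bv'\wedge\x$ is divisible by $q$ and has length $O(\theta BH)$. In other words,
\begin{equation}\label{vprime}
\bv'\in\Pi_\x+q\Z^5\qquad\text{and}\qquad\mathrm{dist}(\bv',\Pi_\x\otimes\R)\ll\theta B.
\end{equation}

We first show that $\rho\gg H^{-1}$. If $\bv'\notin\Pi_\x$, then (b) gives $qB\leq|\bv'\wedge\x|\ll\theta BH$. If $\bv'\in\Pi_\x$, then $\bv'=\pm\bv$, so that $\x$ and $\y$ both lie in $\Lambda_\bv$. In this case $q\det\Lambda_\bv\ll\theta H^2$, and $\rho\gg B^3H^{-2}\geq H^{-1}$.

Next we count the vectors $\bv'$ that occur. Together with $\bv$, which also satisfies \eqref{vprime}, they generate a lattice of some rank $j$. If $j=1$, there are at most two of them. If $j\geq2$, then \eqref{vprime} shows that this lattice has determinant at least $q^{j-2}$, and that the symmetric convex hull of the vectors has $j$-dimensional volume $O(B^j\theta^{j-2})$. When $j=2$, the determinant exceeds $B^{5/9}$, by (a). By Lemma \ref{classical}(ii), the number of vectors $\bv'$ is therefore
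\[
\ll B^{3/2}+\rho B^3+\rho^3B^5.
\]

For fixed $\bv'$, two non-proportional choices of $\y$ generate a sublattice of $\Lambda_{\bv'}$ of index divisible by $q$. The angle between them is thus $\gg qB^3H^{-2}=qB^{-7/3}$. As they all lie within an angle $O(\theta)$ of $\pm\x$, there are $O(1+\rho B^{7/3})$ choices of $\y$. By \eqref{GMweight}, the sum in (S4) is
\[
\ll\bigl(B^{-7/2}+\rho B^{-2}+\rho^3\bigr)\bigl(B^{-7/3}+\rho\bigr).
\]
Since $B^{-1}\ll\rho^{3/8}$, this is $O(\rho^{21/16}\rho^{7/8})=O(\rho^{35/16})$.
\end{proof}

This completes the construction of the sampling family, and with it the proof of Theorem \ref{GM}.

\begin{thebibliography}{99}

\bibitem{ABRS} M. Aka, E. Breuillard, L. Rosenzweig and N. de Saxc\'e, \emph{Diophantine approximation on matrices and Lie groups}, Geom. Funct. Anal. \textbf{28} (2018), 1--57.

\bibitem{BLS} T. Browning, P. Le Boudec and W. Sawin, \emph{The Hasse principle for random Fano hypersurfaces}, Ann. of Math. (2) \textbf{197} (2023), 1115--1203.

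\bibitem{BD} J. Br\"udern and R. Dietmann, \emph{Random Diophantine equations, I}, Adv. Math. \textbf{256} (2014), 18--45.

\bibitem{Ca} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem{DK} O. Debarre and A. Kuznetsov, \emph{Gushel--Mukai varieties: classification and birationalities}, Algebr. Geom. \textbf{5} (2018), 15--76.

\bibitem{Ek} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. \textbf{40} (1991), 53--59.

\bibitem{FHP} T. Fisher, W. Ho and J. Park, \emph{Everywhere local solubility for hypersurfaces in products of projective spaces}, Res. Number Theory \textbf{7} (2021).

\bibitem{FMT} J. Franke, Yu. I. Manin and Yu. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. \textbf{95} (1989), 421--435.

\bibitem{KM96} D. Y. Kleinbock and G. A. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2 \textbf{171} (1996), 141--172.

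\bibitem{KM98} D. Y. Kleinbock and G. A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. (2) \textbf{148} (1998), 339--360.

\bibitem{KO} S. Kobayashi and T. Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. \textbf{13} (1973), 31--47.

\bibitem{MSG} A. Mohammadi and A. Salehi Golsefidy, \emph{Translate of horospheres and counting problems}, Amer. J. Math. \textbf{136} (2014), 1301--1346.

\bibitem{Pe95} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. \textbf{79} (1995), 101--218.

\bibitem{Pe17} E. Peyre, \emph{Libert\'e et accumulation}, Doc. Math. \textbf{22} (2017), 1615--1659.

\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{PV} B. Poonen and J. F. Voloch, \emph{Random Diophantine equations}, in: Arithmetic of higher-dimensional algebraic varieties, Progr. Math. \textbf{226}, Birkh\"auser, 2004, 175--184.

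\bibitem{dS} N. de Saxc\'e, \emph{Groupes arithm\'etiques et approximation diophantienne}, habilitation thesis, 2020.

\bibitem{Sch} W. M. Schmidt, \emph{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. \textbf{35} (1968), 327--339.

\end{thebibliography}

\end{document}
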